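\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\DkS}{\textsc{D$k$S}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\QP}{\mathrm{QP}}
\newcommand{\SUBEXP}{\mathrm{SUBEXP}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\List}{List}
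\DeclareMathOperator{\id}{id}

\title{Almost-Polynomial Ratio Quasi-NP-Hardness of Approximating\\ \textsc{Densest $k$-Subgraph}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\textsc{Densest $k$-Subgraph} (\DkS) asks for $k$ vertices of an $N$-vertex graph that span as many edges as possible. The largest inapproximability ratio known for it under a worst-case assumption is $2^{(\log N)^{1-\varepsilon}}$. That bound is due to Manurangsi and needs Almost-ETH, the hypothesis that 3SAT requires time $2^{n^{1-o(1)}}$. Under the standard assumptions that NP has no quasi-polynomial or no subexponential time algorithms, only approximation schemes have been ruled out.

We prove that, for every $\varepsilon>0$, \DkS{} cannot be approximated within $2^{(\log N)^{1-\varepsilon}}$ unless NP has quasi-polynomial time algorithms. If 3SAT requires time $2^{n^{\gamma}}$ for some $\gamma>0$, and in particular under Almost-ETH, the ratio rises to $N^{1/(\log\log N)^{12}}$. Both bounds hold against quasi-polynomial time algorithms. They come from a single deterministic reduction, built on a quasi-random PCP whose queries form a low-degree curve of algebraic branching programs.
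\end{abstract}

\section{Introduction}

An instance of \textsc{Densest $k$-Subgraph} (\DkS) consists of a simple undirected graph on $N$ vertices and an integer $k\le N$. A solution is a set of $k$ vertices, and its value is the number of edges with both ends in the set. An algorithm has approximation ratio $\rho$ if its solution always has at least a $1/\rho$ fraction of the optimal value.

All known polynomial-time algorithms have polynomial ratios. Kortsarz and Peleg~\cite{KP93} obtained $\tilde O(N^{0.3885})$, Feige, Kortsarz and Peleg~\cite{FKP01} brought the exponent below $1/3$, and Bhaskara et al.~\cite{BCCFV10} reached $O(N^{1/4+\varepsilon})$. More can be done when the graph is promised to contain a $k$-clique, the case of \emph{perfect completeness}. There Feige and Seltser~\cite{FS97} find a $(1-\varepsilon)$ fraction of the optimum in time $N^{O(\log N/\varepsilon)}$.

Lower bounds have required a variety of special assumptions. On the average-case side, Feige~\cite{Fei02} ruled out a polynomial-time approximation scheme (PTAS) assuming that random 3SAT is hard to refute. Alon et al.~\cite{AAMMW11} obtained larger ratios from random $k$-AND and from planted clique. Manurangsi, Rubinstein and Schramm~\cite{MRS21} ruled out ratio $o(k)$ assuming that planted clique has no $N^{o(\log N)}$-time algorithm. On the worst-case side, every constant ratio is ruled out by the Small Set Expansion Hypothesis~\cite{RS10}, and some ratio $2^{(\log N)^{\varepsilon}}$ by a conjecture on low-degree 2-CSPs~\cite{CDGT23}.

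Much less is known under standard assumptions. Khot~\cite{Kho06} used his quasi-random PCP to rule out a PTAS unless NP has randomized subexponential time algorithms. Very recently Rashkovits~\cite{Ras26} showed that a PTAS would imply $\mathrm P=\NP$, conditional on intermediate statements in OpenAI's preprint on \textsc{Uniform Sparsest Cut}~\cite{Ope26}. He also reports a subsequent proof of constant-factor NP-hardness by Czupor. The gap in Khot's and in Rashkovits's reduction is a constant close to one.

The strongest worst-case bound is that of Manurangsi~\cite{Man26}, following Braverman et al.~\cite{BKRW17}. He ruled out polynomial-time $2^{(\log N)^{1-\varepsilon}}$-approximation, with perfect completeness, under \emph{Almost-ETH}: for no $\gamma>0$ can 3SAT on $n$ variables be decided in time $O(2^{n^{1-\gamma}})$. An earlier version of his paper obtained the ratio $N^{1/(\log\log N)^{O(1)}}$ from the Exponential Time Hypothesis (ETH), but ETH has since been refuted (see~\cite{MIT26}). His reduction takes time at least $2^{n^{3/4}}$ even for a constant gap. It would therefore say nothing if 3SAT turned out to be solvable in time, say, $2^{n^{2/3}}$.

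\subsection{Our Results}

We weaken the assumption and increase the ratio. Write $\QP$ for deterministic quasi-polynomial time and $\SUBEXP$ for $\bigcap_{\gamma>0}\mathrm{DTIME}(2^{n^\gamma})$.

\begin{theorem}\label{thm:main}
The following hold for \DkS{} on $N$-vertex graphs, even bipartite ones.
\begin{enumerate}
\item[(i)] If $\NP\not\subseteq\QP$, then for every constant $\varepsilon\in(0,1)$, no quasi-polynomial time algorithm has approximation ratio $2^{(\log N)^{1-\varepsilon}}$.
\item[(ii)] If $\NP\not\subseteq\SUBEXP$, and in particular if Almost-ETH holds, then no quasi-polynomial time algorithm has approximation ratio $N^{1/(\log\log N)^{12}}$.
\end{enumerate}
\end{theorem}

{\bf Comparison to Previous Results.} Part~(i) obtains the ratio of~\cite{Man26} from $\NP\not\subseteq\QP$ in place of Almost-ETH. To our knowledge, it is the first super-constant inapproximability result for \DkS{} under that assumption, or even under the assumption of part~(ii). The ratio in part~(ii) is asymptotically larger than $2^{(\log N)^{1-\varepsilon}}$ for every $\varepsilon>0$. So part~(ii) improves on~\cite{Man26} in the ratio, the assumption and the running time at once. It also restores the form of the ratio that was lost with ETH. The results that rest on average-case assumptions or on other conjectures are incomparable to ours.

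Our instances do not have perfect completeness. This cannot be avoided in Theorem~\ref{thm:main}, because the Feige--Seltser algorithm solves that case in quasi-polynomial time. For graphs promised to contain a $k$-clique, we do not improve on~\cite{Man26}.

{\bf Techniques.} The closest construction is Khot's quasi-random PCP~\cite{Kho06}, which was adapted by Khot and Saket~\cite{KS16} and by Hair and Sahai~\cite{HS26}. We take its outline: start from a minimum distance problem, let the dense set be the zero set of a linear proof, and analyze the queries by Fourier analysis. Its queries satisfy one linear relation. Our verifier makes $q$ queries, for a very large $q$, and \emph{every} $c=O(\log n)$ of them satisfy a linear relation. In the soundness case every $c$ of them behave almost independently, and a $c$-th moment bound gives a gap of $q^{\Omega(1/c)}$. Constraints given by linear codes play a similar role in the integrality gaps of Bhaskara et al.~\cite{BCVGZ12}, where the independence comes from choosing the instance at random.

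The new step is to obtain this independence in a worst-case reduction. Each query is a read-once algebraic branching program~\cite{Nis91}, randomized as in Kilian~\cite{Kil88}, and the queries lie on a curve that is linear in each layer. The soundness proof removes one layer at a time. It uses an agreement test for linear maps, whose analysis follows the local-to-global scheme of Impagliazzo, Kabanets and Wigderson~\cite{IKW12} and of Bhangale, Dinur and Livni Navon~\cite{BDL17}. We do not use the PCP Theorem or any of the recent results mentioned above.

{\bf Implications of Our Results.} As noted in~\cite{Man26}, known reductions carry \DkS{} to several other problems with only a polynomial loss in the ratio. In addition, Laekhanukit, Manurangsi and Trabelsi~\cite[Theorem~1]{LMT26} showed that if no constant gap version of \DkS{} is in P, then \textsc{Densest At-Least-$k$-Subgraph} has no $(3/2-\varepsilon)$-approximation. Combining these reductions with ours gives the following.

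\begin{corollary}
Assume $\NP\not\subseteq\QP$ and fix $\varepsilon>0$. No polynomial-time algorithm has ratio $2^{(\log N)^{1-\varepsilon}}$ for \textsc{Densest At-Most-$k$-Subgraph}~\cite{AC09}, \textsc{Smallest $m$-Edge Subgraph}~\cite{CDK12}, \textsc{Steiner $k$-Forest}~\cite{HJ06} or \textsc{Quadratic Knapsack}~\cite{Pis07}. None has ratio $3/2-\varepsilon$ for \textsc{Densest At-Least-$k$-Subgraph}.
\end{corollary}

\section{Preliminaries and Notations}

Logarithms are to base two, and $[m]=\{1,\dots,m\}$. Random choices are uniform unless stated otherwise. Throughout, $p$ is a power of two, $\F$ is the field of order $q=p^2$, and $\K$ is its subfield of order $p$. Vector spaces are finite-dimensional and over $\F$ by default.

Let $\psi(x)=(-1)^{\mathrm{Tr}(x)}$, where $\mathrm{Tr}:\F\to\F_2$ is the trace. A real function $f$ on a space $V$ has Fourier coefficients $\hat f(\alpha)=\E_y f(y)\psi(\alpha(y))$ for $\alpha\in V^*$.

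We use polynomials in one variable $t$ with coefficients in a vector space, and write $P_m$ for the coefficient of $t^m$ in $P$. For distinct $t_1,\dots,t_c\in\F$, put $\lambda_i=\prod_{i'\ne i}(t_i-t_{i'})^{-1}$. Lagrange interpolation gives
\begin{equation}\label{eq:lagrange}
\sum_{i=1}^c\lambda_iP(t_i)=P_{c-1}\qquad\text{whenever }\deg P\le c-1 .
\end{equation}

\subsection{Complexity Assumptions}

The \emph{size} of a 3SAT formula is its number of variables plus its number of clauses. Each clause has three literals, not necessarily distinct. A formula on $n$ variables without repeated clauses has size $O(n^3)$. Hence Almost-ETH implies $\NP\not\subseteq\SUBEXP$, which in turn implies $\NP\not\subseteq\QP$. Our reduction is deterministic, so Theorem~\ref{thm:main} extends to randomized algorithms under the randomized versions of these assumptions.

\subsection{Random Linear Maps and Linearity Testing}

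We use three standard facts without further comment.
\begin{itemize}
\item A nonzero polynomial of total degree $m$ over $\F$ vanishes at a random point with probability at most $m/q$ (Schwartz--Zippel).
\item If $\Theta$ is a nonzero linear map on $H$ and $X\in\Hom(Y,H)$ is random, then $\Pr[\Theta X=0]\le q^{-\dim Y}$.
\item A random linear map between two spaces whose dimensions differ by $m\ge0$ fails to have full rank with probability at most $q^{-m}/(q-1)$.
\end{itemize}

The next lemma is a form of the spectral bound for inclusion graphs of subspaces. A proof is given in Appendix~\ref{app:inclusion}.

\begin{lemma}\label{lem:inclusion}
Let $Y\subseteq Y'$ be a subspace of codimension $m$, let $H$ be any space, and let $B\in\Hom(Y',H)$ be random.
\begin{enumerate}
\item[(i)] Let $J:Y\to Y'$ be a random injective linear map. Every real function $F$ on $\Hom(Y,H)$ satisfies $\Var_B\big(\E_JF(BJ)\big)\le q^{-m}\Var(F)$.
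\item[(ii)] If a real function $F'$ on $\Hom(Y',H)$ satisfies $F'(Bg)=F'(B)$ for all $B$ and all $g\in\GL(Y')$, then $\Var\big(\E[F'(B)\mid B|_Y]\big)\le q^{-m}\Var(F')$.
\end{enumerate}
\end{lemma}

We also need the classical linearity test.

\begin{theorem}[\cite{BLR93,BCLR08}]\label{thm:blr}
Let $\phi$ be a map between finite abelian groups with $\Pr_{x,x'}[\phi(x+x')\ne\phi(x)+\phi(x')]\le\gamma<1/6$. Then some group homomorphism differs from $\phi$ on at most a $2\gamma$ fraction of the points.
\end{theorem}

\subsection{A Minimum Distance Problem for Tensors}

Our starting point is the hardness of finding a linear functional that vanishes unusually often on a given list of tensors of rank at most five. Put $\cT=(\F^8)^{\otimes D}$. For an array $\omega=(a_{l,r})_{l\in[5],r\in[D]}$ of vectors in $\F^8$, let
\[
\eta_\omega=\sum_{l=1}^5a_{l,1}\otimes\dots\otimes a_{l,D}\in\cT .
\]

\begin{lemma}\label{lem:source}
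Let $\varphi$ be a 3SAT formula of size $n\ge2$, and let $D=2\lceil\log(n+1)\rceil$. In time $q^{O(D)}$ one can list a multiset $\Omega$ of arrays, whose size is a power of two, such that
\begin{itemize}
\item \emph{(Completeness)} if $\varphi$ is satisfiable, some nonzero $S\in\cT^*$ has $\Pr_{\omega\in\Omega}[S(\eta_\omega)=0]\ge1/p$;
\item \emph{(Soundness)} if $\varphi$ is unsatisfiable, every nonzero $S\in\cT^*$ has $\Pr_{\omega\in\Omega}[S(\eta_\omega)=0]\le D^2/q$.
\end{itemize}
\end{lemma}

The proof, in Appendix~\ref{app:source}, combines the linearization of quadratic equations from~\cite{ALMSS98} with a multilinear variant of the sum-check protocol~\cite{LFKN92}.

\section{The Reduction and Proof of the Main Theorem}

The reduction takes a formula $\varphi$ of size $n\ge2$ and an integer $b\ge\log n$. It aims for a gap of $2^b$. Let $D$ and $\Omega$ be as in Lemma~\ref{lem:source}, with parameters
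\[
c=2D+3,\qquad h=90c^3,\qquad j=h(c+1),\qquad p=2^{c\,(b+1+\lceil\log(20c)\rceil)} .
\]
Thus $c\ge11$ and $q\ge(40c)^{2c}$. We use these bounds freely to absorb constants and powers of $c$.

{\bf A line of linear maps.} Let $V_0=\F^h$. Let $V_1$ and $V_1^+$ be the spaces of $h$-tuples of polynomials in $\F[s]$ of degree at most $c-1$ and at most $c$, respectively. Put $V=V_0\oplus V_1$ and $V^+=V_0\oplus V_1^+$, so that $V\subset V^+$ and $\dim V=j$. For $t\in\F$ define $\iota_t:V\to V^+$ by
\[
\iota_t(x,Q)=(x,(s+t)Q).
\]
Then $\iota_t=\iota_0+t\pi$, where $\pi(x,Q)=(0,Q)$. Since $\F$ has characteristic two, $\iota_t(V_1)$ consists of the tuples that vanish at $s=t$. For $l\in[5]$, let $e_l\in V_1$ be the tuple with the constant $1$ in position $l$ and zeros elsewhere. Let $E$ be the span of these five vectors and let $e=e_1+\dots+e_5$.

{\bf Programs.} Put $V^{(r)}=V$ for $r\in[D]$. Put $V^{(0)}=\F$, in which each $e_l$ is understood to be $1$. Let $H_r=V^{(r-1)}\otimes\F^8$. A \emph{program} is a pair $(X,y)$ with $X=(X_1,\dots,X_D)$, $X_r\in\Hom(V,H_r)$ and $y\in V$. Let $\cP$ be the set of programs. The \emph{value} of a program is
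\[
z(X,y)=\Pi_Dy\in\cT,\qquad\text{where }\Pi_1=X_1\text{ and }\Pi_r=(\Pi_{r-1}\otimes\id)X_r .
\]
It is multilinear in $X_1,\dots,X_D,y$, and every pure tensor is the value of some program. The group $\GL(V)^D$ acts on programs by changing the basis between consecutive layers:
\[
(X,y)^g=(X^g,g_D^{-1}y),\qquad X^g_r=(g_{r-1}^{-1}\otimes\id)X_rg_r,\qquad g_0=1 .
\]
This action preserves the value. A function on $\cP$ is \emph{invariant} if it is constant on orbits.

{\bf Curves.} A \emph{curve} consists of
\begin{itemize}
\item an element $\omega=(a_{l,r})$ of $\Omega$;
\item for each $r\in[D]$, a linear map $B_r:V^+\to H_r$ with $B_re_l=e_l\otimes a_{l,r}$ for all $l\in[5]$;
\item a polynomial $y(t)$ of degree at most $D+2$, with coefficients in $V$, such that $y_{D+2}\in\F e$.
\end{itemize}
At $t\in\F$ the curve passes through the program $(X(t),y(t))$, where $X_r(t)=B_r\iota_t$. In a random curve, $\omega$ is uniform, and given $\omega$ the remaining components are uniform and independent.

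{\bf The graph.} We first define a simple bipartite graph on $L\cup R$.
\begin{itemize}
\item A vertex of $L$ is a curve together with a polynomial $\sigma(t)$ of degree at most $c-1$ with coefficients in $\Hom(V,V)^D$.
\item $R=\F\times\cP$.
\item For each $t\in\F$ with $\sigma(t)\in\GL(V)^D$, the vertex of $L$ is joined to $\big(t,(X(t),y(t))^{\sigma(t)}\big)$.
\end{itemize}
Put $k_L=pq^{-c}|L|$ and $k_R=c|\cP|$. These are integers, as $|L|$ is a power of two and at least $q^c$. The output graph $G$ has $k_R$ copies of each vertex of $L$ and $k_L$ copies of each vertex of $R$. Two copies are adjacent when their originals are. Finally, set $k=2k_Lk_R$ and $Z=k_L^2k_Rq/2$.

\begin{theorem}\label{thm:reduction}
For an absolute constant $K$, the triple $(G,k,Z)$ can be computed in time $2^{Kb\log^{11}n}$, and
\begin{itemize}
\item \emph{(Completeness)} if $\varphi$ is satisfiable, some $k$ vertices of $G$ span at least $Z$ edges;
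\item \emph{(Soundness)} if $\varphi$ is unsatisfiable, every $k$ vertices of $G$ span fewer than $2^{-b}Z$ edges.
\end{itemize}
\end{theorem}

Theorem~\ref{thm:main} follows by choosing $b$, which we do in Subsection~\ref{subsec:final}. The soundness in Theorem~\ref{thm:reduction} rests on the next lemma. It says that invariant functions see any $c$ points of a random curve as nearly independent.

\begin{lemma}\label{lem:quasi}
Suppose that $\varphi$ is unsatisfiable. Let $t_1,\dots,t_c\in\F$ be distinct, and let $f_1,\dots,f_c:\cP\to[0,1]$ be invariant functions with means $\beta_1,\dots,\beta_c$. Then, over a random curve,
\[
\E\prod_{i=1}^cf_i(X(t_i),y(t_i))\le\prod_{i=1}^c\beta_i+\frac{D^2}{q}\prod_{i=1}^c\beta_i^{1-1/c}+q^{-c}.
\]
\end{lemma}

We first deduce the theorem from the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
\emph{Running time.} Apart from $\omega$, a vertex of $L$ or $R$ is described by $O(cDj^2)=O(c^{10})$ field elements. So $G$ can be constructed in time $q^{O(c^{10})}$. The bound follows because $c=O(\log n)$ and $\log q=O(b\log n)$.

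\emph{Completeness.} Let $S$ be given by Lemma~\ref{lem:source}, and let $A_R=\{(t,X,y)\in R: S(z(X,y))=0\}$. The function $S\circ z$ is a nonzero polynomial of degree $D+1$ on $\cP$. Hence $|A_R|\le(D+1)|\cP|\le k_R$.

Along a curve, $z(X(t),y(t))$ is a polynomial in $t$ of degree at most $D+(D+2)=c-1$. Its coefficient of $t^{c-1}$ is the value of the program $((B_r\pi)_r,y_{D+2})$. Since $B_r\pi e_l=e_l\otimes a_{l,r}$, this value is a multiple of $\eta_\omega$. Fix $\omega$ with $S(\eta_\omega)=0$, and fix $B_1,\dots,B_D$. Then $y(\cdot)\mapsto S(z(X(\cdot),y(\cdot)))$ is a linear map into the polynomials of degree at most $c-2$. Its kernel has density at least $q^{-(c-1)}$.

So $S(z(X(t),y(t)))$ vanishes identically for at least a $p^{-1}q^{-(c-1)}=pq^{-c}$ fraction of the curves. At least $k_L$ vertices of $L$ are built on such curves, and all their neighbors lie in $A_R$. Averaging over $\sigma$ shows that their average degree is at least $q(1-D/(q-1))\ge q/2$. Let $A_L$ consist of the $k_L$ of largest degree among them. The copies of $A_L\cup A_R$ form a set of at most $k$ vertices that spans at least $k_Lk_R\cdot k_Lq/2=Z$ edges.

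\emph{Soundness.} Consider $k$ vertices of $G$, and let $x_u\in[0,1]$ be the fraction of the copies of $u\in L\cup R$ that are among them. Then $\sum_{u\in L}x_u\le2k_L$ and $\sum_{v\in R}x_v\le2k_R$. The number of edges spanned is $k_Lk_R\sum_{u\sim v}x_ux_v$. This expression is linear in each side, so under these constraints it is maximized at a $0/1$ vector. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
e(A_L,A_R)\le10c\,k_Lq\,p^{-1/c}\qquad\text{whenever }|A_L|\le2k_L\text{ and }|A_R|\le2k_R,
\end{equation}
where $e(A_L,A_R)$ counts the edges between $A_L\subseteq L$ and $A_R\subseteq R$. Indeed, (\ref{eq:goal}) bounds the number of edges spanned in $G$ by $20c\,p^{-1/c}Z<2^{-b}Z$.

For $t\in\F$ let $f_t(X,y)=\Pr_{g\in\GL(V)^D}[(t,(X,y)^g)\in A_R]$. This is an invariant function. Its mean $\beta_t$ is the density of $A_R$ in $\{t\}\times\cP$, so $\sum_t\beta_t\le2c$. By concavity, $\big(\sum_t\beta_t^{1-1/c}\big)^c\le q(2c)^{c-1}$.

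Take a random $u\in L$ and distinct $t_1,\dots,t_c$. The values $\sigma(t_i)$ are uniform and independent. So the probability that $u$ has a neighbor in $A_R\cap(\{t_i\}\times\cP)$ for every $i$ is at most $\E\prod_if_{t_i}(X(t_i),y(t_i))$. Let $m(u)$ be the number of neighbors of $u$ in $A_R$. Summing Lemma~\ref{lem:quasi} over all tuples of distinct $t_i$ gives
\[
\E_u\big[m(u)(m(u)-1)\cdots(m(u)-c+1)\big]\le(2c)^c+D^2(2c)^{c-1}+1\le(4c)^c .
\]
The falling factorial is at least $\max\{m(u)-c,0\}^c$. By H\"older's inequality and $|L|/k_L=q^c/p$,
\[
e(A_L,A_R)\le c|A_L|+|A_L|^{1-1/c}\big(|L|(4c)^c\big)^{1/c}\le2ck_L+8c\,k_Lq\,p^{-1/c}.
\]
This proves (\ref{eq:goal}).
\end{proof}

We turn to Lemma~\ref{lem:quasi}. The large Fourier coefficients of $f_i(X,\cdot)$ attach to $X$ a few linear functionals on $V$. We will decode these into functionals on $\cT$, one layer at a time. The intermediate objects have the following form.

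Let $H$ and $W$ be spaces. An \emph{$(H,W)$-table} is a function $\rho:\Hom(V,H)\times\Hom(V,W)\to[0,1]$ such that
\[
\sum_\alpha\rho(X,\alpha)\le1\quad\text{and}\quad\rho(Xg,\alpha g)=\rho(X,\alpha)\qquad\text{for all }X,\alpha\text{ and all }g\in\GL(V).
\]
We call the second condition \emph{covariance}. One may think of $\rho$ as a randomized procedure that answers the question $X$ by $\alpha$ with probability $\rho(X,\alpha)$, and gives no answer with the remaining probability. For $\Theta\in\Hom(H,W)$ define
\[
\agr_\rho(\Theta)=\E_X\rho(X,\Theta X),\qquad\List(\rho)=\{\Theta:\agr_\rho(\Theta)\ge\delta\},\qquad\text{where }\delta=q^{-20c^2}.
\]
Say that $X$ \emph{separates} a set of maps if $\Theta\mapsto\Theta X$ is injective on that set. A random $X$ fails to separate a set of $m$ maps with probability at most $m^2q^{-j}$. It follows that
\begin{equation}\label{eq:listsize}
|\List(\rho)|<2/\delta .
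\end{equation}
Otherwise, summing $\agr_\rho$ over $m=2/\delta$ members of the list would give $2\le1+m^3q^{-j}$, which is false.

The \emph{decoding} of $\rho$ is the function $\rho^\downarrow$ on $\Hom(H,W)$ that vanishes outside $\List(\rho)$ and on the list equals
\[
\rho^\downarrow(\Theta)=\E_X\big[\rho(X,\Theta X)\,\mathbf 1\{X\text{ separates }\List(\rho)\}\big].
\]
By (\ref{eq:listsize}), for $\Theta\in\List(\rho)$ we have
\begin{equation}\label{eq:agrdown}
\agr_\rho(\Theta)\le\rho^\downarrow(\Theta)+q^{-h}.
\end{equation}
Jensen's inequality and the separation condition give, for $m\in\{1,2\}$,
\begin{equation}\label{eq:norms}
\sum_\Theta\rho^\downarrow(\Theta)^m\le\E_X\sum_\alpha\rho(X,\alpha)^m,\qquad\max_\Theta\rho^\downarrow(\Theta)\le\E_X\max_\alpha\rho(X,\alpha).
\end{equation}

The next lemma, proved in Subsection~\ref{subsec:layer}, removes one layer and lowers a degree by one. Its error is additive, so it can be applied $D$ times at little cost.

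\begin{lemma}\label{lem:layer}
Let $t_1,\dots,t_c\in\F$ be distinct and let $\rho_1,\dots,\rho_c$ be $(H,W)$-tables. Let $r\in[D]$, $a_1,\dots,a_5\in H$ and $\cZ\subseteq W^5$. Define
\begin{align*}
\cA&=\{\alpha\in\Hom(V,W)[t]:\deg\alpha\le r,\ (\alpha_re_l)_{l\in[5]}\in\cZ\},\\
\cA'&=\{\Theta\in\Hom(H,W)[t]:\deg\Theta\le r-1,\ (\Theta_{r-1}a_l)_{l\in[5]}\in\cZ\}.
\end{align*}
If $B\in\Hom(V^+,H)$ is random subject to $Be_l=a_l$ for all $l\in[5]$, then
\[
\E_B\sum_{\alpha\in\cA}\prod_{i=1}^c\rho_i(B\iota_{t_i},\alpha(t_i))\le\sum_{\Theta\in\cA'}\prod_{i=1}^c\rho_i^\downarrow(\Theta(t_i))+3c\,q^{-2c^2}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:quasi}]
\emph{Step 1: Fourier expansion.} Let $\hat f_i(X,\cdot)$ be the Fourier transform of $f_i(X,\cdot)$. Every tuple in $(V^*)^c$ can be written as $(\lambda_i\alpha(t_i))_i$ for a unique $\alpha\in V^*[t]$ of degree at most $c-1$. The average of $\psi\big(\sum_i\lambda_i\alpha(t_i)(y(t_i))\big)$ over $y(\cdot)$ is $1$ if
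\[
\sum_i\lambda_it_i^m\alpha(t_i)=0\quad(0\le m\le D+1)\qquad\text{and}\qquad\sum_i\lambda_it_i^{D+2}\alpha(t_i)(e)=0,
\]
and is $0$ otherwise. Applying (\ref{eq:lagrange}) for $m=0,1,\dots$ in turn, these conditions say that $\deg\alpha\le D$ and $\alpha_D(e)=0$. Let $\cA_D$ be the set of such $\alpha$. For fixed $\omega,B_1,\dots,B_D$ we obtain
\begin{equation}\label{eq:fourier}
\E_{y(\cdot)}\prod_if_i(X(t_i),y(t_i))=\sum_{\alpha\in\cA_D}\prod_i\hat f_i(X(t_i),\lambda_i\alpha(t_i)).
\end{equation}

\emph{Step 2: small coefficients.} Let $\tau=q^{-c-1}$. Consider the terms of (\ref{eq:fourier}) whose $i$-th factor has absolute value below $\tau$. Split the other $2D+2$ indices into two sets of size $D+1$. The values of $\alpha$ on either set determine $\alpha$. By Cauchy--Schwarz and Parseval's identity, the absolute values of these terms sum to at most $\tau$. Define
\[
\rho_i^{D}(X;\alpha)=\tau\,|\hat f_i(X,\lambda_i\alpha)|\cdot\mathbf 1\{|\hat f_i(X,\lambda_i\alpha)|\ge\tau\}\qquad(\alpha\in V^*).
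\]
Then (\ref{eq:fourier}) is at most
\begin{equation}\label{eq:truncated}
c\tau+\tau^{-c}\sum_{\alpha\in\cA_D}\prod_i\rho_i^D(X(t_i);\alpha(t_i)).
\end{equation}

\emph{Step 3: removing the layers.} For $0\le r\le D$ let $W_r$ be the dual of $(\F^8)^{\otimes(D-r)}$. Thus $W_D=\F$, $W_0=\cT^*$, and $\Hom(H_r,W_r)$ is canonically $\Hom(V^{(r-1)},W_{r-1})$. By downward induction on $r$ we define nonnegative functions $\rho_i^r(X_{\le r};\alpha)$, where $X_{\le r}=(X_1,\dots,X_r)$ and $\alpha\in\Hom(V^{(r)},W_r)$, such that
\begin{equation}\label{eq:inv}
\sum_\alpha\rho_i^r(X_{\le r};\alpha)\le1,\qquad\rho_i^r(X^g_{\le r};\alpha g_r)=\rho_i^r(X_{\le r};\alpha)\quad\text{for all }g\in\GL(V)^r .
\end{equation}
For $r=D$, the first property holds because $\rho_i^D(X;\alpha)\le\hat f_i(X,\lambda_i\alpha)^2$. The second holds because $f_i$ is invariant.

Suppose that (\ref{eq:inv}) holds for some $r\ge1$, and fix $X_{\le r-1}$. Taking $g=(1,\dots,1,g_r)$ shows that $\rho_i^r$, as a function of $(X_r,\alpha)$, is an $(H_r,W_r)$-table. Let $\rho_i^{r-1}(X_{\le r-1};\cdot)$ be its decoding. The first property for $r-1$ follows from (\ref{eq:norms}). For the second, take $g_r=1$ in (\ref{eq:inv}). The table at $X^g_{\le r-1}$ is then the table at $X_{\le r-1}$ after the change of coordinates $g_{r-1}\otimes\id$ in $H_r$, and decoding commutes with changes of coordinates in $H_r$.

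The final functions $\rho_i^0$ are defined on $\cT^*$. \emph{They do not depend on $\omega$.} Since $f_i\ge0$, we have $|\hat f_i(X,\cdot)|\le\hat f_i(X,0)$. Iterating (\ref{eq:norms}) and using Parseval's identity therefore gives
\begin{equation}\label{eq:final-norms}
\max_S\rho_i^0(S)\le\tau\beta_i,\qquad\sum_S\rho_i^0(S)^2\le\tau^2\beta_i .
\end{equation}

Now fix $\omega=(a_{l,r})$. Let $\cA_r$ be the set of $\alpha\in\Hom(V^{(r)},W_r)[t]$ of degree at most $r$ with
\[
\sum_{l=1}^5(\alpha_re_l)(a_{l,r+1}\otimes\dots\otimes a_{l,D})=0 .
\]
For $r=D$ this agrees with the earlier definition, and $\cA_0=\{S\in\cT^*:S(\eta_\omega)=0\}$. Put
\[
\Sigma_r(\omega)=\E_{B_1,\dots,B_r}\sum_{\alpha\in\cA_r}\prod_i\rho_i^r(X_{\le r}(t_i);\alpha(t_i)).
\]
Fixing $B_1,\dots,B_{r-1}$ fixes $c$ tables, one for each $i$. Apply Lemma~\ref{lem:layer} to them with $a_l=e_l\otimes a_{l,r}$, and with $\cZ$ chosen so that $\cA=\cA_r$. Then $\cA'=\cA_{r-1}$. Hence $\Sigma_r(\omega)\le\Sigma_{r-1}(\omega)+3c\,q^{-2c^2}$ for every $r\in[D]$.

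\emph{Step 4: the global functionals.} By (\ref{eq:final-norms}), $\sum_S\rho_i^0(S)^c\le\tau^c\beta_i^{c-1}$. The soundness in Lemma~\ref{lem:source} and H\"older's inequality give
\[
\E_\omega\Sigma_0(\omega)=\sum_{S\in\cT^*}\Pr_\omega[S(\eta_\omega)=0]\prod_i\rho_i^0(S)\le\tau^c\Big(\prod_i\beta_i+\frac{D^2}q\prod_i\beta_i^{1-1/c}\Big),
\]
where the first term accounts for $S=0$. The average of (\ref{eq:truncated}) is $c\tau+\tau^{-c}\E_\omega\Sigma_D(\omega)$. The total error is therefore $c\tau+3cD\,\tau^{-c}q^{-2c^2}\le q^{-c}$, as required.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:layer}}\label{subsec:layer}

We need two propositions. The first concerns the maps $B\iota_{t_i}$. Any two of them determine the others, so they are far from independent. However, the subspaces $\iota_{t_i}(V_1)$ are in general position, and this is all that matters to a function that ignores the choice of basis.

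Regard $\GL(V_1)$ as the subgroup of $\GL(V)$ that fixes $V_0$ pointwise and preserves $V_1$. Let $\cJ$ be the set of linear maps $J:V\to V^+$ that are the identity on $V_0$ and map $V_1$ injectively onto a subspace of $V_1^+$ meeting $E$ trivially. Each $\iota_t$ belongs to $\cJ$.

\begin{proposition}\label{prop:mixing}
Let $B$ and $t_1,\dots,t_c$ be as in Lemma~\ref{lem:layer}, and let $J,J_1,\dots,J_c$ be independent random elements of $\cJ$.
\begin{enumerate}
\item[(a)] If $\Phi:\Hom(V,H)^c\to[0,1]$ is invariant under $\GL(V_1)$ in each argument separately, then
\[
\E\Phi(B\iota_{t_1},\dots,B\iota_{t_c})\le\E\Phi(BJ_1,\dots,BJ_c)+2q^{-h}.
\]
\item[(b)] Let $F$ map $\Hom(V,H)$ into the unit ball of a Euclidean space, and let $\bar F(X_0)=\E[F(X)\mid X|_{V_0}=X_0]$. Then
\[
\E_B\big\|\E_JF(BJ)-\bar F(B|_{V_0})\big\|^2\le q^{5-h}.
\]
\item[(c)] If $F_1,\dots,F_c:\Hom(V,H)\to[0,1]$ are invariant under $\GL(V)$, then $\E_B\prod_iF_i(B\iota_{t_i})\le\prod_i\E F_i+q^{-h/3}$.
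\end{enumerate}
\end{proposition}

The second is an agreement test. Suppose that two questions coincide on $V_0$ and are otherwise independent. If the answers coincide on $V_0$ with noticeable probability, then the table correlates with a global linear map.

\begin{proposition}\label{prop:agree}
Let $\rho$ be an $(H,W)$-table, and let $\alpha$ be its answer to a random question $X$. Put
\[
\mu(X_0,\alpha_0)=\Pr\big[\alpha|_{V_0}=\alpha_0\bigm|X|_{V_0}=X_0\big],
\]
where an event that refers to $\alpha$ includes the requirement that an answer is given. If $\E_{X_0}\sum_{\alpha_0}\mu(X_0,\alpha_0)^2\ge q^{-4c^2}$, then $\List(\rho)\ne\emptyset$.
\end{proposition}

These are proved in Subsections~\ref{subsec:mixing} and~\ref{subsec:agree}.

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
Call a pair $(X,\alpha)$ \emph{$i$-explained} if $\alpha=\Theta X$ for some $\Theta\in\List(\rho_i)$. We split the terms on the left-hand side according to whether $(B\iota_{t_i},\alpha(t_i))$ is $i$-explained for every $i$.

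\emph{Terms with an unexplained factor.} Fix $i$, and obtain $\rho'$ from $\rho_i$ by setting its value to zero on all $i$-explained pairs. Then $\rho'$ is a table with an empty list.

Given $X^1,\dots,X^c$, answer $X^i$ using $\rho'$ and each other $X^{i'}$ using $\rho_{i'}$, all independently. Let $\Phi(X^1,\dots,X^c)$ be the probability that all the answers $\alpha^1,\dots,\alpha^c$ are given and satisfy
\[
\sum_{i'}\lambda_{i'}\,\alpha^{i'}|_{V_0}=0 .
\]
By covariance, $\Phi$ is invariant under $\GL(V_1)$ in each argument. Every $\alpha\in\cA$ has degree at most $c-2$, so its values $\alpha(t_{i'})$ satisfy the displayed relation by (\ref{eq:lagrange}). These values also determine $\alpha$. Hence the terms whose $i$-th factor is unexplained contribute at most
\[
\E\Phi(B\iota_{t_1},\dots,B\iota_{t_c})\le\E\Phi(BJ_1,\dots,BJ_c)+2q^{-h},
\]
by Proposition~\ref{prop:mixing}(a).

Let $F(X)$ be the vector indexed by $\alpha_0\in\Hom(V_0,W)$ with entries $\sum_{\alpha:\,\alpha|_{V_0}=\alpha_0}\rho'(X,\alpha)$. It has Euclidean norm at most one. Given $B$, the answers to $BJ_1,\dots,BJ_c$ are independent, and the other answers leave only one admissible value for $\alpha^i|_{V_0}$. So the conditional expectation of $\Phi$ is at most the largest entry of $\E_JF(BJ)$, and thus at most its norm. Proposition~\ref{prop:agree}, applied to $\rho'$, gives $\E\|\bar F\|^2<q^{-4c^2}$. By Proposition~\ref{prop:mixing}(b),
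\[
\E\Phi(BJ_1,\dots,BJ_c)\le q^{-2c^2}+q^{(5-h)/2}.
\]
Summing over $i$, the terms with an unexplained factor contribute at most $2c\,q^{-2c^2}$.

\emph{Terms with all factors explained.} Let $\Theta\in\Hom(H,W)[t]$ range over the polynomials of degree at most $c-1$ with $\Theta(t_i)\in\List(\rho_i)$ for all $i$. By (\ref{eq:listsize}) there are at most $q^{21c^3}$ of them. Let $\cE_\Theta$ be the event that some $\alpha\in\cA$ has $\alpha(t_i)=\Theta(t_i)B\iota_{t_i}$ for all $i$. Such an $\alpha$ is unique. The remaining terms therefore contribute at most
\begin{equation}\label{eq:explained}
\sum_\Theta\E_B\Big[\mathbf 1_{\cE_\Theta}\prod_i\rho_i\big(B\iota_{t_i},\Theta(t_i)B\iota_{t_i}\big)\Big].
\end{equation}
We distinguish three cases according to $m=\deg\Theta$.
\begin{enumerate}
\item $m>r$. Each $\iota_t$ is the identity on $V_0$. So on $\cE_\Theta$ the polynomials $\alpha(t)|_{V_0}$ and $\Theta(t)B|_{V_0}$ agree at $c$ points, and hence are equal. This forces $\Theta_mB|_{V_0}=0$, which has probability at most $q^{-h}$.
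\item $m=r$. The polynomial $\Theta(t)B\iota_t$ has degree at most $r+1\le c-1$, so on $\cE_\Theta$ it equals $\alpha(t)$. Its coefficient of $t^{r+1}$, namely $\Theta_rB\pi$, must then vanish. The map $B$ is uniform on a complement of $E$ in $V_1=\pi(V)$. So this has probability at most $q^{-(hc-5)}\le q^{-h}$.
\item $m\le r-1$, including $\Theta=0$. Again $\alpha(t)=\Theta(t)B\iota_t$ on $\cE_\Theta$, and so $\alpha_re_l=\Theta_{r-1}B\pi e_l=\Theta_{r-1}a_l$. Thus $\cE_\Theta$ is empty unless $\Theta\in\cA'$. The functions $X\mapsto\rho_i(X,\Theta(t_i)X)$ are invariant under $\GL(V)$. By Proposition~\ref{prop:mixing}(c) and (\ref{eq:agrdown}), the term of (\ref{eq:explained}) is at most
\[
\prod_i\agr_{\rho_i}(\Theta(t_i))+q^{-h/3}\le\prod_i\rho_i^\downarrow(\Theta(t_i))+2q^{-h/3}.
\]
\end{enumerate}
Hence (\ref{eq:explained}) is at most $\sum_{\Theta\in\cA'}\prod_i\rho_i^\downarrow(\Theta(t_i))+2q^{21c^3-h/3}$. As $h/3=30c^3$, the last term is at most $c\,q^{-2c^2}$. This completes the proof.
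\end{proof}

\subsection{Proof of Proposition~\ref{prop:mixing}}\label{subsec:mixing}

\begin{proof}
(a) Call a tuple $\Lambda=(\Lambda_1,\dots,\Lambda_c)$ of linear maps $V_1^+\to\F^h$ \emph{generic} if each $\Lambda_i$ is injective on $E$ and the joint map $V_1^+\to\F^{hc}$ is surjective. Call $(J_i)_i\in\cJ^c$ generic if $J_i(V_1)=\ker\Lambda_i$ for all $i$, for some generic $\Lambda$. The evaluation maps at $t_1,\dots,t_c$ form a generic tuple, so $(\iota_{t_i})_i$ is generic.

Let $\Gamma$ be the group of automorphisms of $V_1^+$ that fix $E$ pointwise, extended by the identity on $V_0$. We claim that $\Gamma$ acts transitively on the tuples of kernels of generic tuples. Let $\Lambda$ and $\Lambda'$ be generic. After composing each $\Lambda_i'$ with an element of $\GL(\F^h)$, which does not change its kernel, we may assume that $\Lambda$ and $\Lambda'$ agree on $E$. Both are injective on $E$, so they have linear right inverses $\chi,\chi':\F^{hc}\to V_1^+$ whose images contain $E$. Let $T$ send $\chi'(w)$ to $\chi(w)$ for all $w$, and map $\ker\Lambda'$ isomorphically onto $\ker\Lambda$. Then $T\in\Gamma$ and $\Lambda T=\Lambda'$, which proves the claim.

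It follows that, for random $T\in\Gamma$ and independent random $g_i\in\GL(V_1)$, the tuple $(T\iota_{t_i}g_i)_i$ is uniform among the generic tuples in $\cJ^c$. Since $BT$ has the same distribution as $B$, the left-hand side of (a) equals the expectation of $\Phi(BJ_1,\dots,BJ_c)$ conditioned on $(J_i)_i$ being generic.

It remains to bound the fraction of non-generic tuples. The subspaces $J_i(V_1)$ are distributed as the kernels of random maps $\Lambda_i$, conditioned on each being surjective and injective on $E$. This condition has probability at least $1-q^{-h}-cq^{5-h}\ge1/2$. Without it, the joint map fails to be surjective with probability at most $q^{-h}$, because $\dim V_1^+=hc+h$. So the fraction is at most $2q^{-h}$.

(b) Fix $X_0=B|_{V_0}$ and write $V_1^+=E\oplus E'$. Then $J|_{V_1}=J_E+J'$, where $J_E\in\Hom(V_1,E)$ is uniform and $J':V_1\to E'$ is an independent random injection. The map $B|_E$ is fixed and $B'=B|_{E'}$ is uniform. For $Y\in\Hom(V_1,H)$ let $F_1(Y)=\E_{J_E}F(X_0,\,Y+B|_EJ_E)$, where a map on $V$ is written as the pair of its restrictions to $V_0$ and $V_1$. Then $\E F_1=\bar F(X_0)$ and $\E_JF(BJ)=\E_{J'}F_1(B'J')$. Since $\dim E'-\dim V_1=h-5$, the bound follows by applying Lemma~\ref{lem:inclusion}(i) to each coordinate of $F_1$ and summing.

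(c) By (a), the left-hand side is at most $\E_B\prod_i\E_JF_i(BJ)+2q^{-h}$. Lemma~\ref{lem:inclusion}(ii), applied to $V_0\subseteq V$, gives $\Var(\bar F_i)\le q^{-hc}$. Together with (b), this gives
\[
\E_B\big|\E_JF_i(BJ)-\E F_i\big|\le q^{(5-h)/2}+q^{-hc/2}.
\]
All the factors lie in $[0,1]$. So the total error is at most $2q^{-h}+c\,(q^{(5-h)/2}+q^{-hc/2})\le q^{-h/3}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:agree}}\label{subsec:agree}

\begin{proof}
Write $\epsilon=q^{-4c^2}$, so that $\delta=\epsilon^5$. We first find linear maps that explain the table locally, given the question on $V_0$. We then show that one of them works globally.

\emph{Step 1: good pairs.} Fix linearly independent $v,v'\in V_1$. For a pair $(X_0,\alpha_0)$, and for $x\in H$ and $w\in W$, let
\[
\nu(x,w)=\Pr\big[\alpha|_{V_0}=\alpha_0,\ \alpha v=w\bigm|X|_{V_0}=X_0,\ Xv=x\big],\qquad\kappa(X_0,\alpha_0)=\E_x\sum_{w\ne w'}\nu(x,w)\nu(x,w').
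\]
Ask two random questions that coincide on $Y=V_0\oplus\F v$, and answer them independently by $\alpha$ and $\alpha'$. Then $\E_{X_0}\sum_{\alpha_0}\kappa(X_0,\alpha_0)$ is the probability that $Y\cap\ker(\alpha-\alpha')=V_0$. By covariance, this probability is the same with any other hyperplane of $Y$ in place of $V_0$. There are at least $q^h$ hyperplanes and the events are disjoint. Hence $\E_{X_0}\sum_{\alpha_0}\kappa\le q^{-h}$.

Call $(X_0,\alpha_0)$ \emph{good} if $\mu\ge\epsilon/2$ and $\kappa\le\mu^2/10^4$. The other pairs contribute at most $\epsilon/2+10^4q^{-h}\le3\epsilon/4$ to $\E_{X_0}\sum_{\alpha_0}\mu^2$. Therefore
\begin{equation}\label{eq:goodmass}
\E_{X_0}\sum_{\alpha_0:\,(X_0,\alpha_0)\text{ good}}\mu(X_0,\alpha_0)\ge\epsilon/4 .
\end{equation}

\emph{Step 2: a linear map for each good pair.} Fix a good pair. Let $\Pr^*$ denote probability conditioned on $X|_{V_0}=X_0$ and $\alpha|_{V_0}=\alpha_0$. We claim that some $\Theta\in\Hom(H,W)$ satisfies
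\begin{equation}\label{eq:local}
{\Pr}^*[\alpha=\Theta X]\ge3/4 .
\end{equation}

Let $F'(X_1)$ be the probability that $\alpha|_{V_0}=\alpha_0$ when the question is $X=(X_0,X_1)$. This function is invariant under $\GL(V_1)$ and has mean $\mu$. Under $\Pr^*$, the pair $(Xv,Xv')$ has density $\E[F'\mid Xv,Xv']/\mu$ with respect to the uniform distribution on $H^2$. By Lemma~\ref{lem:inclusion}(ii), its statistical distance from uniform is at most $q^{(2-hc)/2}/\mu\le0.01$.

Let $\phi(x)$ be a value of $w$ that maximizes $\nu(x,w)$, and let $\nu(x)=\sum_w\nu(x,w)$. Then
\[
\kappa\ge\E_x\big[\nu(x)^2-\nu(x)\,\nu(x,\phi(x))\big]\ge\big(\E_x[\nu(x)-\nu(x,\phi(x))]\big)^2=\mu^2\,{\Pr}^*[\alpha v\ne\phi(Xv)]^2 .
\]
So $\Pr^*[\alpha v\ne\phi(Xv)]\le0.01$. The elements of $\GL(V)$ that fix $V_0$ pointwise preserve $\Pr^*$ and act transitively on $V\setminus V_0$. Hence the same bound holds with any vector of $V\setminus V_0$ in place of $v$.

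Applying it to $v$, $v'$ and $v+v'$ shows that $\phi(x+x')\ne\phi(x)+\phi(x')$ for at most a $0.03+0.01$ fraction of the pairs in $H^2$. By Theorem~\ref{thm:blr}, some additive map $\Theta:H\to W$ differs from $\phi$ on at most a $0.08$ fraction of $H$. Thus $\Pr^*[\alpha v\ne\Theta(Xv)]\le0.1$, and again this extends to every vector of $V\setminus V_0$. Two distinct additive maps on $V$ differ on at least half of $V$, hence on at least a $0.4$ fraction of $V\setminus V_0$. This gives (\ref{eq:local}).

Finally, $\Theta$ is $\F$-linear. For $a\in\F$, the additive map $x\mapsto\Theta(ax)-a\Theta(x)$ vanishes at $Xv$ whenever $\alpha=\Theta X$. So it vanishes on at least a $0.74$ fraction of $H$, and therefore everywhere.

\emph{Step 3: from local to global.} Choose one such $\Theta$ for each good pair, and let $M(X_0)$ be the set of maps chosen for $X_0$. Then $|M(X_0)|\le2/\epsilon$, and
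\begin{equation}\label{eq:cond}
\Pr\big[\alpha=\Theta X\bigm|X|_{V_0}=X_0\big]\ge\epsilon/4\qquad\text{for every }\Theta\in M(X_0).
\end{equation}
For an injective linear map $I:V_0\to V$, let $\cE_I$ be the event that $\alpha=\Theta X$ for some $\Theta\in M(XI)$. By (\ref{eq:goodmass}) and (\ref{eq:local}), $\Pr[\cE_I]\ge\epsilon/8$ when $I$ is the inclusion. By covariance the same holds for every $I$.

Take $I$ and $I'$ random and independent. By Cauchy--Schwarz, $\cE_I\cap\cE_{I'}$ has probability at least $\epsilon^2/64$. The images of $I$ and $I'$ intersect nontrivially with probability at most $q^{2h-j}$. So we can fix $I$ and $I'$ whose images intersect trivially and for which $\Pr[\cE_I\cap\cE_{I'}]\ge\epsilon^2/64-q^{2h-j}$.

Now $X_0=XI$ and $X_0'=XI'$ are uniform and independent. On $\cE_I\cap\cE_{I'}$ we have $\Theta X=\Theta'X$ for some $\Theta\in M(X_0)$ and $\Theta'\in M(X_0')$. Given $X_0$ and $X_0'$, the map $X$ is still uniform on a subspace of dimension $j-2h$. So any two distinct maps satisfy $\Theta X=\Theta'X$ with conditional probability at most $q^{2h-j}$. Therefore
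\[
\Pr[M(X_0)\cap M(X_0')\ne\emptyset]\ge\frac{\epsilon^2}{64}-\Big(1+\frac4{\epsilon^2}\Big)q^{2h-j}\ge\frac{\epsilon^2}{128}.
\]
Fix $X_0$ for which this bound holds over $X_0'$ alone. One of the at most $2/\epsilon$ maps $\Theta\in M(X_0)$ then lies in $M(X_0')$ for at least an $\epsilon^3/256$ fraction of all $X_0'$. By (\ref{eq:cond}), $\agr_\rho(\Theta)\ge\epsilon^4/1024\ge\delta$.
\end{proof}

\subsection{Proof of Inapproximability Results of \DkS}\label{subsec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varphi$ have sufficiently large size $n$. Apply Theorem~\ref{thm:reduction}, and add isolated vertices to $G$ until it has exactly $N=2^{\lceil Kb\log^{11}n\rceil}$ vertices. This does not change the optimum. An algorithm with ratio at most $2^b$ on this instance finds at least $2^{-b}Z$ edges if and only if $\varphi$ is satisfiable.

For (i), take $b=\lceil(\log n)^{12/\varepsilon}\rceil$. Then $(\log N)^\varepsilon\ge\log^{12}n$, and so
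\[
(\log N)^{1-\varepsilon}\le\frac{\lceil Kb\log^{11}n\rceil}{\log^{12}n}\le b .
\]
Since $\log N$ is polylogarithmic in $n$, a quasi-polynomial time algorithm with ratio $2^{(\log N)^{1-\varepsilon}}$ would put 3SAT, and hence NP, in $\QP$.

For (ii), suppose that an algorithm with ratio $N^{1/(\log\log N)^{12}}$ runs in time $2^{(\log N)^a}$, where $a>1$ is a constant. Fix any rational $\gamma>0$ and take $b=\lceil n^\gamma\rceil$. Then $\log\log N\ge\gamma\log n$, and so
\[
\frac{\log N}{(\log\log N)^{12}}\le\frac{\lceil Kb\log^{11}n\rceil}{(\gamma\log n)^{12}}\le b .
\]
Thus 3SAT can be decided in time $O(2^{n^{2a\gamma}})$. As $\gamma$ is arbitrary, $\NP\subseteq\SUBEXP$.
\end{proof}

\section{Conclusion and Open Questions}

We have shown that the almost-polynomial inapproximability of \DkS{} needs no assumption on the precise exponential complexity of 3SAT. It follows from $\NP\not\subseteq\QP$, the assumption under which the same ratio is classically known for \textsc{Label Cover}. We have not tried to optimize the exponents $11$ and $12$.

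Two questions remain. The first is whether every constant ratio is NP-hard. Our curves have degree $\Theta(\log n)$ because the programs have that many layers, so a polynomial-time reduction seems to call for a composition step that preserves Lemma~\ref{lem:quasi}. The second is whether some polynomial ratio $N^{\varepsilon}$ is hard under a worst-case assumption. Theorem~\ref{thm:reduction} misses this by a factor of $O(\log^{11}n)$ in the exponent. It would also be interesting to know whether the construction gives large gaps for other problems to which Khot's PCP has been applied, such as \textsc{Min Bisection}.

\appendix

\section{Proof of Lemma~\ref{lem:inclusion}}\label{app:inclusion}

\begin{proof}
(i) The characters of $\Hom(Y,H)$ are $\chi_P(X)=\psi(\mathrm{tr}(PX))$ for $P\in\Hom(H,Y)$, and likewise for $Y'$. We have $\chi_P(BJ)=\chi_{JP}(B)$. For random $J$, the map $JP$ is uniform among the maps $H\to Y'$ with the same kernel as $P$.

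Fix a subspace of $H$ of codimension $r$, where $1\le r\le\dim Y$. It is the kernel of $n_Y=\prod_{i<r}(q^{\dim Y}-q^i)$ maps into $Y$, and of $n_{Y'}=\prod_{i<r}(q^{\dim Y'}-q^i)$ maps into $Y'$. The squared Fourier coefficients of $B\mapsto\E_JF(BJ)$ at the latter maps sum to
\[
\frac1{n_{Y'}}\Big(\sum_P\hat F(P)\Big)^2\le\frac{n_Y}{n_{Y'}}\sum_P\hat F(P)^2\le q^{-m}\sum_P\hat F(P)^2,
\]
where $P$ ranges over the maps into $Y$ with this kernel. Summing over all kernels proves (i).

(ii) We may assume $\E F'=0$. Let $F(X)=\E[F'(B)\mid B|_Y=X]$, which also has mean zero. Replacing $B$ by $Bg$ for a random $g\in\GL(Y')$, and then using Cauchy--Schwarz and (i), we get
\[
\E F^2=\E_B\big[F'(B)F(B|_Y)\big]=\E_B\big[F'(B)\E_JF(BJ)\big]\le q^{-m/2}\sqrt{\E F'^2}\sqrt{\E F^2}.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:source}}\label{app:source}

\begin{proof}
Let $d=D/2\ge2$, so that $2^d\ge n+1$.

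\emph{Quadratic equations.} Introduce $2^d$ unknowns: one called $u_0$, one for each variable of $\varphi$, one for each clause, and dummies for the rest. Impose $u_i^2=u_0u_i$ for every unknown $u_i$. For a literal $\ell$, let $\bar\ell=u_0+u_x$ if $\ell=x$ and $\bar\ell=u_x$ if $\ell=\neg x$. For a clause $\ell_1\vee\ell_2\vee\ell_3$ with unknown $u_i$, impose $u_0u_i=\bar\ell_1\bar\ell_2$ and $u_i\bar\ell_3=0$.

A satisfying assignment gives a solution over $\F_2$ with $u_0=1$. Conversely, a nonzero solution over $\F$ has $u_0\ne0$. After scaling to $u_0=1$, its entries lie in $\{0,1\}$ and describe a satisfying assignment.

Replace each monomial $u_iu_{i'}$ by the entry $U_{ii'}$ of a $2^d\times2^d$ matrix $U$, and add the equations $U_{ii'}=U_{i'i}$. Keep a maximal linearly independent set of these equations. Viewing $U$ also as a vector indexed by $\{0,1\}^D$, and padding with zero rows, we can write the system as $CU=0$ for a nonzero matrix $C\in\F_2^{2^D\times2^D}$. If $\varphi$ is satisfiable, then $U=uu^{\top}$ is a solution for some nonzero $u\in\F_2^{2^d}$. A symmetric matrix of rank one is a multiple of some $uu^{\top}$. So if $\varphi$ is unsatisfiable, every nonzero solution over $\F$ has rank at least two.

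\emph{The tensors.} Identify $\cT$ with $\F^{2^D}\otimes\F^{2^D}\otimes\F^{2^D}$, where the $r$-th factor $\F^8$ collects the $r$-th bits of the three indices. Write $\mathbf e_I$ for the standard basis vectors of $\F^{2^D}$. A \emph{random product vector} is a tensor product of independent random two-dimensional vectors. Choose independent random product vectors
\[
w,w',x,x'\in\F^{2^D},\qquad\zeta\in\F^{2^d},\qquad\xi,\xi'\in\K^{2^d}.
\]
Fix an entry $C_{I_1I_2}=1$, put $\mathbf e^*=\mathbf e_{I_1}\otimes\mathbf e_{I_2}$, and let $\Delta=\sum_I\mathbf e_I\otimes\mathbf e_I$. Define $\eta=\eta_1+\eta_2+\eta_3$, where
\[
\eta_1=w\otimes x'\otimes x+(w^{\top}Cx')\,\mathbf e^*\otimes x,\qquad
\eta_2=w'\otimes\Delta,\qquad
\eta_3=\mathbf e^*\otimes\big((\xi+\xi')\otimes\zeta\big).
\]
The tensor $\Delta$ is the $D$-th tensor power of a vector in $\F^2\otimes\F^2$. So $\eta_2$ is a pure tensor in $(\F^8)^{\otimes D}$, and each of $\eta_1$ and $\eta_3$ is a sum of two pure tensors. Let $\Omega$ contain one array $\omega$ with $\eta_\omega=\eta$ for each outcome of the random choices. Its size is a power of two and is $q^{O(D)}$.

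For $S\in\cT^*$ define $U$ by $U_I=S(\mathbf e^*\otimes\mathbf e_I)$. Call $S$ \emph{consistent} if $S(\mathbf e_{I''}\otimes\mathbf e_{I'}\otimes\mathbf e_I)=C_{I''I'}U_I$ for all $I,I',I''$. Every $U$ arises from exactly one consistent $S$. For consistent $S$,
\[
S(\eta_1)=0,\qquad S(\eta_2)=w'^{\top}CU,\qquad S(\eta_3)=(\xi+\xi')^{\top}U\zeta,
\]
where $U$ is read as a vector in the second identity and as a matrix in the third.

\emph{Completeness.} Take the consistent $S$ with $U=uu^{\top}$, where $u\in\F_2^{2^d}$ is a nonzero solution. Then $S\ne0$ and $S(\eta)=(\xi^{\top}u+\xi'^{\top}u)(u^{\top}\zeta)$. The values $\xi^{\top}u$ and $\xi'^{\top}u$ are independent and identically distributed in $\K$. They are therefore equal with probability at least $1/p$, and in that case $S(\eta)=0$.

\emph{Soundness.} Let $\varphi$ be unsatisfiable and $S\ne0$. The tensors $\eta_1,\eta_2,\eta_3$ are independent. There are three cases.
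\begin{enumerate}
\item $S$ is not consistent. Then $S(\eta_1)$ is a nonzero homogeneous polynomial of degree $3D$ in the factors of $w,x',x$. Fixing $\eta_2$ and $\eta_3$ gives $\Pr[S(\eta)=0]\le3D/q\le D^2/q$.
\item $S$ is consistent and $CU\ne0$. Then $S(\eta_2)$ is a nonzero homogeneous polynomial of degree $D$ in the factors of $w'$. So $\Pr[S(\eta)=0]\le D/q$.
\item $S$ is consistent and $CU=0$. Then $U\ne0$, so $U$ has rank at least two, and $S(\eta)=(\xi+\xi')^{\top}U\zeta$. Vectors over $\K$ that are independent over $\K$ remain so over $\F$. Hence $\{v\in\K^{2^d}:v^{\top}U=0\}$ has codimension at least two over $\K$. Choose a two-dimensional space $M$ of $\K$-linear forms that vanish on it. With $\psi_\K$ a nontrivial additive character of $\K$,
\[
\Pr[(\xi+\xi')^{\top}U=0]\le\frac1{p^2}\sum_{\ell\in M}\big(\E_\xi\psi_\K(\ell(\xi))\big)^2 .
\]
For $\ell\ne0$, average first over the last factor of $\xi$. This shows that $\E_\xi\psi_\K(\ell(\xi))$ is the probability that $\ell(\xi)$ vanishes identically as a function of that factor. By Schwartz--Zippel over $\K$, this probability is at most $d/p$. So the displayed bound is at most $(1+d^2)/q$. When $(\xi+\xi')^{\top}U\ne0$, the value $S(\eta)$ vanishes with probability at most $d/q$ over $\zeta$. In total, $\Pr[S(\eta)=0]\le(1+d+d^2)/q\le D^2/q$.\qedhere
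\end{enumerate}
\end{proof}

\end{document}
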